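\documentclass[11pt]{article}

\title{Proof of the closing lemma for Newton's equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conv}{Convention}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\eqdef}{\;{:=}\;}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\op}{\operatorname}
\newcommand{\vol}{\op{vol}}
\newcommand{\pr}{\op{pr}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\maketitle

\begin{abstract}
  We prove that for a generic potential on the plane, the periodic
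  solutions of Newton's equation are dense, and indeed
  equidistributed, in every compact component of a given energy level.
  Only the potential is perturbed, and the result holds in both the
  smooth and the real analytic categories.  The proof adapts the
  method of thin surgeries which Hutchings and Taubes used for the
  Arnold chord conjecture, with the surgery now performed along
  periodic orbits.
\end{abstract}

\section{Introduction}

\subsection{The closing problem for potentials}

Let $V:\R^2\to\R$ be a smooth function.  {\em Newton's equation\/}
\[
\ddot q=-\nabla V(q)
\]
defines a local flow $\varphi^t$ on the phase space $\R^4=\{(q,v)\}$
which preserves the energy $H=\frac12|v|^2+V(q)$.  Suppose that $E$ is
a regular value of $V$ and that $Y$ is a compact component of
$H^{-1}(E)$.  The projection $\pr(q,v)=q$ maps $Y$ onto a compact
component $\Omega$ of $\{V\le E\}$, called a {\em Hill region}.  The
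fibers are circles, which shrink to points over $\partial\Omega$.  The
flow preserves the {\em Liouville measure\/} $m$ on $Y$, which is
uniform on each circle and projects to Lebesgue measure on $\Omega$.

A {\em periodic orbit\/} is a nonconstant trajectory
$\gamma:\R/T\Z\to\R^4$.  It determines a measure $\mu_\gamma$, the
pushforward of $dt$.  We say that periodic orbits {\em
  equidistribute\/} in $Y$ if $m$ is a weak$^*$ limit of finite sums
$\sum_ja_j\mu_{\gamma_j}$, with $a_j\ge0$ and $\gamma_j$ a periodic
orbit in $Y$.  In this case they are dense in $Y$.

A {\em space of perturbations\/} is a real Fr\'echet space $\mc{B}$
which is continuously included as a dense subspace of
$C^\infty(\R^2)$.  Here $C^\infty(\R^2)$ has the topology of uniform
convergence of each derivative on compact sets.  Examples are
$C^\infty(\R^2)$ itself; the real functions with a bounded holomorphic
extension to $\{|\op{Im}q|<1\}\subset\C^2$; and the entire functions
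$\sum_\alpha c_\alpha q^\alpha$ with $\sum_\alpha
w_\alpha|c_\alpha|<\infty$, for any positive weights with
$w_\alpha^{1/|\alpha|}\to\infty$.  We will prove:

\begin{theorem}
\label{thm:main}
Let $V_0\in C^\infty(\R^2)$, let $E\in\R$, and let $\mc{B}$ be a space
of perturbations.  Then for all $u$ in a residual subset of $\mc{B}$,
the number $E$ is a regular value of $V_0+u$, and the periodic orbits
of $V_0+u$ equidistribute in every compact component of its energy
level $E$.
\end{theorem}

\begin{corollary}
\label{cor:main}
\begin{description}
\item{(a)} Let $\mc{U}\subset\R^4$ be an open set which meets a
  compact component, free of equilibria, of the energy level $E$ of
  $V_0$.  Then there are arbitrarily small $u\in\mc{B}$ such that
  $V_0+u$ has a periodic orbit of energy $E$ through $\mc{U}$.  If
  $\mc{B}$ contains the polynomials as a dense subspace, one can take
  $u$ to be a polynomial.
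\item{(b)} If $V_0(q)\to+\infty$ as $|q|\to\infty$, and if the
  elements of $\mc{B}$ are bounded, then for generic $u\in\mc{B}$ the
  periodic orbits of $V_0+u$ are dense in $\R^4$.
\end{description}
\end{corollary}

This is a version of Poincar\'e's conjecture \cite[\S36]{poincare}
that the periodic solutions of the equations of dynamics are dense.
If the Hamiltonian may be perturbed by an arbitrary function on phase
space, then generic density was proved in the $C^2$ topology by
Pugh-Robinson \cite{pr}.  In the $C^\infty$ topology, Irie proved
generic density \cite{irie1} and equidistribution \cite{irie2} for
Reeb flows in three dimensions.  See \cite{ai} for surface maps and
\cite{cep} for the recent extension to stable hypersurfaces.  In these
results the perturbed system is generally no longer given by a
potential.

The difficulty with potentials is that a function of $q$ cannot be
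localized in phase space.  The same difficulty arises when one perturbs
a Riemannian metric, see \cite{rifford,xue} and \cite[\S8]{cg}.  In
that setting Rifford \cite{rifford} closed orbits by $C^1$-small
perturbations and Xue \cite{xue} treated perturbations of flat tori.
Also, Irie \cite{irie1} and Li-Staffa \cite{ls} obtained generic
density and equidistribution of closed geodesics after projection to a
closed surface.  For potentials, Figalli-Rifford \cite{fr} used
$C^2$-small perturbations to close certain action-minimizing orbits.
We know of no earlier proof of Corollary~\ref{cor:main} in the $C^r$
topology for any $r\ge2$.  Note that the flow on $Y$ is not the
geodesic flow of the Jacobi metric on a closed surface: this metric
degenerates along $\partial\Omega$, where trajectories stop and turn
back.

\subsection{Spectral invariants of embedded contact homology}

Let $(Y,\xi)$ be a closed connected three-manifold with a cooriented
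contact structure, and let $\lambda$ be a contact form for $\xi$.  The
{\em action\/} of a Reeb orbit $\gamma$ is $\int_\gamma\lambda$.  The
{\em action spectrum\/} of $\lambda$ is the set of finite sums of
actions of Reeb orbits, including the empty sum.  It has measure zero
\cite[\S2]{irie1}.  Write $\vol(\lambda)=\int_Y\lambda\wedge d\lambda>0$.

\begin{theorem}[\cite{qech,cgh,cghr}, see also {\cite[\S2]{irie1}}]
\label{thm:ech}
There are functions $c_1,c_2,\ldots$ from the set of contact forms for
$\xi$ to $[0,\infty)$ such that:
\begin{description}
\item{(Scaling)} $c_k(a\lambda)=ac_k(\lambda)$ for each constant $a>0$.
\item{(Monotonicity)} If $h\ge0$ is a smooth function, then
  $c_k(e^h\lambda)\ge c_k(\lambda)$.
\item{(Spectrality)} $c_k(\lambda)$ lies in the action spectrum of
  $\lambda$.
\item{(Weyl Law)} $\lim_{k\to\infty}c_k(\lambda)^2/k=2\vol(\lambda)$.
\end{description}
\end{theorem}

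Here $c_k$ is the action level at which a fixed nonzero class, of
grading $2k+\text{const}$ in a torsion spin-c structure, appears in
embedded contact homology (ECH).  Monotonicity comes from the cobordism
maps on filtered ECH of \cite{ht1,ht2}, and the Weyl Law comes from
Seiberg-Witten theory.  Only the four listed properties will be used.
The first two imply that $c_k$ is continuous.

\subsection{Surgery along periodic orbits}

Our strategy is taken from the proof of the chord conjecture by
Hutchings and Taubes \cite{ht1}.  They perform a surgery which is so
thin that, in the absence of Reeb chords, it leaves the Reeb orbits
below a given action unchanged.  They remove the bound on the action by
comparing surgeries of different thickness.  They then find that ECH
cannot detect the surgery, whereas by Seiberg-Witten theory it must.
We follow the same steps with a different surgery, which changes the
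volume instead of the topology.  Accordingly the Weyl Law takes the
place of their exact triangle.

Given a periodic orbit $\Gamma$, we cut the region $\{H\le E\}$ along
the set where the position lies on the curve traced by $\Gamma$ and the
velocity is tangent to this curve, and we insert a thin slab.  In the
limit as the slab becomes thin, the periodic orbits of bounded action
stay the same.  However their actions increase in proportion to the
number of times that they cross $\Gamma$ in the plane.  By comparing
this increase with the increase in volume, we find a limit $\mu$ of
sums of periodic orbits such that:
\begin{description}
\item{(i)} $\mu$ projects to Lebesgue measure on $\Omega$;
\item{(ii)} $\mu$ crosses each regular periodic orbit
  (Definition~\ref{def:regular}) at least as often as $m$ does.
\end{description}
Property (i) is what one gets by varying the potential, as in
\cite{mns,irie2,ls}, and it gives no direct control of the directions
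of the velocities.  Property (ii) implies that $\mu$ crosses {\em
  itself\/} at least as often as $m$ does.  But among measures
satisfying (i), the self-crossing number is largest exactly when the
unoriented directions are uniformly distributed.  Since Newton's
equation is reversible, this gives Theorem~\ref{thm:main}.

Two complications have to be dealt with.  First, as in \cite{ht1}, the
thickness of the surgery must go to zero as the action bound goes to
infinity, while the Weyl Law concerns a single contact form.  We
therefore show that the numbers $c_k$ are insensitive to the thickness,
uniformly in $k$.  Second, we have no cutoff functions in $\mc{B}$, so
the orbit $\Gamma$ moves as the potential varies, and the surgery has
to move with it.  Both points follow from one integration by parts, see
Proposition~\ref{prop:surgery}.

Our surgery is a form of symplectic inflation.  The closest earlier
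result to (ii) is that of Hutchings \cite{hfreq}, who uses spectral
invariants to find Reeb orbits that intersect a given surface
frequently; see also \cite{bhs}.  The crossing number of measures is
modeled on Bonahon's intersection form \cite{bonahon}, and the final
step is a Fourier series argument like Hurwitz's proof of the
isoperimetric inequality.  Reversibility is essential here, and we make
no claim about systems with a magnetic term.

\paragraph{Contents of the rest of the paper.}
In \S\ref{sec:families} we estimate the change in $c_k$ along a family
of contact forms.  In \S\ref{sec:regular} we specify the generic
condition on the potential.  The surgery is constructed in
\S\ref{sec:surgery} and used in \S\ref{sec:crossing} to obtain (i) and
(ii).  Theorem~\ref{thm:main} and its corollary are proved at the end
of \S\ref{sec:equi}.

\section{ECH and families of contact forms}
\label{sec:families}

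The following lemma says that the variation of $c_k$ is controlled by
the short Reeb orbits, whether or not they are nondegenerate.  The last
step of its proof is Irie's argument from \cite{irie1}.

\begin{lemma}
\label{lem:variation}
Let $\{\lambda_r\}_{r\in[r_0,r_1]}$ be a smooth family of contact forms
for $\xi$, let $\kappa\in\R$, and let $\Lambda>\max_rc_k(\lambda_r)$.
Suppose that
\[
\int_\gamma\partial_r\lambda_r\le\kappa\int_\gamma\lambda_r
\]
for every $r$ and every Reeb orbit $\gamma$ of $\lambda_r$ with action
$\le\Lambda$.  Then $c_k(\lambda_{r_1})\le
e^{\kappa(r_1-r_0)}c_k(\lambda_{r_0})$.
\end{lemma}

\begin{proof}
  Note first that $c_k$ is invariant under contact isotopies.  Indeed,
  along such an isotopy it varies continuously in a fixed set of
  measure zero.

  Let $\kappa'>\kappa$.  It suffices to show that the continuous
  function $e^{-\kappa'r}c_k(\lambda_r)$ is nonincreasing.  For this it
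  is enough to show that its value at any given point, which we may
  call $r=0$, is at least its value at all slightly larger $r$.  Write
  $e^{-\kappa'r}\lambda_r=e^{rh+O(r^2)}\lambda_0$.  Let $R$ be the Reeb
  vector field of $\lambda_0$, let $\phi^t$ be its flow, and let $Z$ be
  the union of its orbits of action $\le\Lambda$, a compact set.  The
  average of $h$ over each such orbit is at most $\kappa-\kappa'$.  So
  for $S$ large, the function $h_S=S^{-1}\int_0^Sh\circ\phi^t\,dt$ is
  negative on $Z$.  We have $h_S=h+R(g)$, where
  \[
  g=\frac1S\int_0^S\int_0^th\circ\phi^{t'}\,dt'\,dt.
  \]
  If $\theta_r$ is the flow of the contact Hamiltonian $g$, then it
  follows that
  \[
  \theta_r^*\big(e^{-\kappa'r}\lambda_r\big)=e^{rh_S+O(r^2)}\lambda_0.
  \]
  Choose a smooth function $\chi\ge0$ which vanishes near $Z$ and
  satisfies $\chi>h_S$ everywhere.  By Scaling and Monotonicity,
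  $e^{-\kappa'r}c_k(\lambda_r)\le c_k(e^{r\chi}\lambda_0)$ for small
  $r\ge0$.  By compactness, if $r$ is small then each Reeb orbit of
  $e^{r\chi}\lambda_0$ with action $\le\Lambda$ is close to $Z$, and so
  is a Reeb orbit of $\lambda_0$ with the same action.  Thus for small
  $r$, the continuous function $c_k(e^{r\chi}\lambda_0)$ takes values
  in the action spectrum of $\lambda_0$.  It is therefore equal to
  $c_k(\lambda_0)$.
\end{proof}

\section{Regular orbits}
\label{sec:regular}

From now on we normalize $E=0$.  Call a compact set $N\subset\R^2$ a
{\em well\/} for $V$ if $V>0$ on $\partial N$, the set
$\Omega=N\cap\{V\le0\}$ is nonempty and connected, and $\nabla V\ne0$
on $N\cap\{V=0\}$.  This condition is open in $V$.  Given a well, $Y$
denotes the zero energy level over $\Omega$, and an {\em orbit\/} means
a periodic orbit in $Y$.

Define the {\em action\/} of a finite measure $\mu$ on $Y$ by
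$\mc{A}(\mu)=\int|v|^2d\mu$, and write
$\mc{A}(\gamma)=\mc{A}(\mu_\gamma)$.  No trajectory in $Y$ stays in
$\{v=0\}$.  So the action is positive, and by compactness bounded away
from zero, on the set of invariant probability measures.

The involution $\iota(q,v)=(q,-v)$ reverses the flow.  Since the speed
on $Y$ is determined by the position, we have:
\begin{description}
\item{(*)} Two trajectories in $Y$ which pass over the same point with
  linearly dependent velocities agree, up to time shift and reversal.
\end{description}

Let $\gamma$ be an orbit with minimal period $T$.  If its velocity never
vanishes, we call it a {\em rotation}.  Its {\em trace\/} is then the
immersed circle $c(x)=q(Tx)$, $x\in\R/\Z$.  Otherwise we call it a {\em
  brake orbit}.  After a time shift, $q$ is then even and is at rest
exactly at the times $0$ and $T/2$, at two distinct points of
$\partial\Omega$.  By Whitney's theorem on even functions,
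$q(t)=c(\cos(2\pi t/T))$ for a smooth map $c:[-1,1]\to\Omega$, which we
again call the trace.  Since $\ddot q=-\nabla V\neq0$ at the rest
points, $c$ is an immersion transverse to $\partial\Omega$.  By (*),
all self-intersections of a trace are transverse and lie in the
interior of $\Omega$.

If $n(x)$ is a unit normal to a trace $c$, then the map
\begin{equation}
\label{eqn:fermi}
(x,y)\longmapsto c(x)+yn(x)
\end{equation}
is an immersion for small $|y|$.  It pulls back the Euclidean metric to
$A(x,y)^2dx^2+dy^2$ with $A>0$.

\begin{definition}
\label{def:regular}
A rotation is {\em regular\/} if $1$ is not an eigenvalue of its
linearized return map.  A brake orbit is {\em regular\/} if the
linearized flow from one rest point to the other does not take the
tangent line of the curve $K=Y\cap\{v=0\}$ into the span of $TK$ and
the flow direction.
\end{definition}

By the implicit function theorem, a regular orbit persists as a regular
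orbit of the same type under small perturbations of $V$, and it varies
smoothly in smooth families.  Now fix $V_0$, $\mc{B}$ and $N$, and let
$\mc{O}_N$ be the open set of $u\in\mc{B}$ such that $N$ is a well for
$V_0+u$.  The next lemma is in the spirit of \cite{kt,rr,bernard}.  We
include a proof because $\mc{B}$ need not contain cutoff functions.

\begin{lemma}
\label{lem:approx}
Let $u\in\mc{O}_N$, and let $\gamma$ be an orbit of $V=V_0+u$, taken
with its minimal period.  Then there are $u_n\to u$ in $\mc{B}$ and
regular orbits of $V_0+u_n$ which converge to $\gamma$, together with
their periods.
\end{lemma}

\begin{proof}
  Choose a small box $[x_0,x_1]\times[-\epsilon,\epsilon]$ in the
  coordinates \eqref{eqn:fermi} which lies in the interior of $\Omega$
  and meets the trace only along $y=0$.  Consider trajectories close to
  $\gamma$ which cross the box from $x_0$ to $x_1$.  On the two
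  sections $x=x_0$ and $x=x_1$ use the canonical coordinates
  $z=(y,\dot y)$.  For small $w\in C^\infty(\R^2)$, the zero energy
  flow of $V+w$ gives an area-preserving transition map $P_w$ between
  the sections, defined near $0$.  Its $1$-jet at $0$ lies in
  $\R^2\times SL_2(\R)$.

  We claim that the derivative at $w=0$ of this $1$-jet is surjective,
  already on functions $w$ supported in the box.  The first variation
  of $P_0^{-1}\circ P_w$ is, up to sign, the Hamiltonian vector field of
  the function $\Phi_w(z)=\int w(q_z(t))\,dt$, where $q_z$ is the
  unperturbed trajectory crossing the box from $z$.  Its
  $y$-coordinate is $\ell_t(z)+O(|z|^2)$, where $\ell_t$ is linear.  If
  $w=\beta(x)y^j$ near $y=0$, then
  \[
  \Phi_w(z)=\int\beta(x(t))\,\ell_t(z)^j\,dt+O(|z|^{j+1}).
  \]
  Since $\ell_t$ and $\dot\ell_t$ are linearly independent, the forms
  $\ell_t$ at three distinct nearby times are pairwise independent.  So
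  they span the linear forms, and their squares span the quadratic
  forms.  Taking $j=1,2$, we see that the $2$-jet of $\Phi_w$ at $0$ is
  arbitrary modulo constants.  This proves the claim.

  Suppose that $\gamma$ is a rotation, and let $R_w$ be the return map
  to the section $x=x_0$.  For $w$ supported in the box, $R_w$ is the
  composition of $P_w$ with a fixed map.  So the derivative of
  $w\mapsto(R_w(0),dR_w(0))\in\R^2\times SL_2(\R)$ is surjective.  It is
  continuous on $C^\infty(\R^2)$, so it remains surjective on some
  finite dimensional subspace of the dense subspace $\mc{B}$.  By the
  submersion theorem, this subspace contains arbitrarily small $w$ with
  $R_w(0)=0$ and $\op{tr}dR_w(0)\ne2$, as required.

  Suppose that $\gamma$ is a brake orbit.  The trajectories of $V+w$
  which start from rest near the first endpoint meet the section
  $x=x_0$ in an embedded curve $\alpha_w(\zeta)$, with $\alpha_0(0)=0$.
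  Those which come to rest near the second endpoint meet the section
  $x=x_1$ in a regular level curve $\{\beta_w=0\}$.  Simple zeroes of
  $g_w=\beta_w\circ P_w\circ\alpha_w$ give regular brake orbits.  If
  $w$ is supported in the box then $\alpha_w$ and $\beta_w$ are
  unchanged.  So by the claim, the derivative of
  $w\mapsto(g_w(0),g_w'(0))$ is surjective.  As before we obtain
  arbitrarily small $w\in\mc{B}$ with $g_w(0)=0$ and $g_w'(0)\ne0$.
\end{proof}

Let $\mc{C}(V)$ denote the weak$^*$ closure of the set of finite sums
$\sum_ja_j\mu_{\Gamma_j}$, where $a_j\ge0$ and the $\Gamma_j$ are
regular orbits of $V$.  This is a convex cone of invariant measures,
and it is preserved by $\iota$.

\begin{definition}
Call $u\in\mc{O}_N$ {\em stable\/} if the following holds.  Whenever
$u_n\to u$ in $\mc{B}$ and $\gamma_n$ is an orbit of $V_0+u_n$ with
period $T_n$, every weak$^*$ limit point of the measures
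$\mu_{\gamma_n}/T_n$ lies in $\mc{C}(V_0+u)$.
\end{definition}

\begin{lemma}
\label{lem:stable}
The elements of $\mc{O}_N$ which are not stable form a meagre set.
\end{lemma}

\begin{proof}
  For $F\in C_c(\R^4)$, let $S_F(u)\in[-\infty,\infty)$ be the supremum
  of the time averages of $F$ over the regular orbits of $V_0+u$.
  Since regular orbits persist, $S_F$ is lower semicontinuous on
  $\mc{O}_N$.  Hence it is continuous outside a meagre set.  Suppose
  that $S_F$ is continuous at $u$ for all $F$ in a countable uniformly
  dense subset of $C_c(\R^4)$.  Let $\mu$ be a limit of measures
  $\mu_{\gamma_n}/T_n$ as in the definition.  By
  Lemma~\ref{lem:approx}, after changing $u_n$ slightly we may assume
  that $\gamma_n$ is regular.  Then $\int F\,d\mu\le S_F(u)$ for all
  $F$ in our dense subset, and hence for all $F$.  By the Hahn-Banach
  theorem, $\mu\in\mc{C}(V_0+u)$.
\end{proof}

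\section{The surgery}
\label{sec:surgery}

Fix a potential $V$ with a well $N$, and regular orbits
$\Gamma_1,\ldots,\Gamma_J$ of which no two agree up to time shift and
reversal.  Let $d_j=1$ if $\Gamma_j$ is a rotation and $d_j=2$ if it is
a brake orbit, so that $\Gamma_j$ covers its trace $d_j$ times.  Also
fix $f\in C^\infty(\R^2)$ and numbers $a_1,\ldots,a_J\ge0$.  The
surgery will depend on a size $s\in[0,s_0]$ and a thickness
$\delta\in(0,\delta_0]$.

\begin{conv}
  The numbers $s_0$ and $\delta_0$ are taken sufficiently small,
  depending on all of the above data.  In particular $s_0a_jd_j\le1$.
  Constants called $C$ or $M$ depend only on $V$, $N$ and the
  $\Gamma_j$, and not on $f$ or the $a_j$.  Constants implicit in
  $O(\cdot)$ may depend on $f$ and the $a_j$.  No constant depends on
  $s$ or $\delta$.
\end{conv}

\paragraph{Sheets.}
Let $V_s=V-sf$, with Hill region $\Omega_s$ and energy level $Y_s$.
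The orbit $\Gamma_j$ extends to a smooth family of regular orbits
$\Gamma_j^s$ of $V_s$, and their traces $c_j^s$ depend smoothly on $s$.
Let $\hat\Gamma^s\subset Y_s$ be the union of all the $\Gamma_j^s$ and
their reversals.

Extend the trace of each brake orbit a little beyond its endpoints, so
that $V_s$ grows at a positive rate along the added pieces.  Formula
\eqref{eqn:fermi} then defines an immersed strip $|y|\le\delta_*$
around each trace, where $\delta_*\ge 2\delta_0$.  We make these choices
first for $s=0$ and then extend them smoothly in $s$.  After shrinking
$N$ and $\delta_*$, we can assume that the ends of the strips lie
outside $N$.  A {\em sheet\/} is a local inverse of one of these
immersions.  Each sheet provides local coordinates $(x,y)$ on the
plane, depending on $s$, and we write $\dot y=dy(v)$.

\paragraph{The Lagrangian.}
Choose a smooth function $b\ge0$ supported in $(-1,1)$ with $\int b=1$.
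Choose a smooth even convex function $\psi$ with $\psi(\eta)=|\eta|$
for $|\eta|\ge1$.  Set
\[
b_\delta(y)=\delta^{-1}b(y/\delta),\qquad
\psi_\delta(\eta)=\delta^3\psi(\eta/\delta^3),\qquad
\rho_\delta(\eta)=\psi_\delta(\eta)-\eta\psi_\delta'(\eta).
\]
Then $|\eta|\le\psi_\delta(\eta)\le|\eta|+\delta^3$ and
$0\le\rho_\delta\le\delta^3$, and $\rho_\delta$ is supported in
$[-\delta^3,\delta^3]$.  For $q\in N$ define
\[
W_j(q,v)\eqdef d_j\sum b_\delta(y)\psi_\delta(\dot y),\qquad
W\eqdef\sum_ja_jW_j,
\]
where the first sum is over the sheets of the $j^{th}$ strip over $q$.
These functions are smooth in $(s,\delta,q,v)$, and they are even and
convex in $v$.  The surgered system is given by the Lagrangian
\begin{equation}
\label{eqn:L}
L_{s,\delta}\eqdef\tfrac12|v|^2-V_s+sW.
\end{equation}
A {\em solution\/} will mean a solution in $N$ of its Euler-Lagrange
equation on which the energy $v\cdot\partial_vL-L$ is zero.  The energy
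equals $\frac12|v|^2+V_s-s\sum a_jd_jb_\delta(y)\rho_\delta(\dot y)$,
summed over all sheets.  So on the zero energy level we have
\begin{equation}
\label{eqn:energy}
0\le\tfrac12|v|^2+V_s\le C\delta^2.
\end{equation}

Although $W$ is large, it hardly affects the motion:

\begin{lemma}
\label{lem:newton}
Every solution satisfies
\begin{equation}
\label{eqn:newton}
|\ddot q+\nabla V_s(q)|\le C\delta.
\end{equation}
Moreover, in each sheet of the $j^{th}$ strip it satisfies
\begin{gather}
\label{eqn:key}
sa_jd_j\,b_\delta(y)\,\psi_\delta''(\dot y)\,|\ddot y|\le C\delta,\\
\label{eqn:ode}
|\ddot y|\le C(|y|+|\dot y|+\delta).
\end{gather}
Trajectories in $Y_s$ satisfy \eqref{eqn:ode} with $\delta=0$.
\end{lemma}

\begin{proof}
  {\em Step 1.\/} Call a sheet {\em active\/} at $(q,v)$ if
  $|y|\le\delta$ and $|\dot y|\le\delta^3$.  If a sheet is not active
  at $(q,v)$, then near $(q,v)$ its contribution to $W$ is a constant
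  multiple of $b_\delta(y)\dot y$.  This is a total time derivative, so
  it does not affect the Euler-Lagrange equation.

  If $\delta_0$ is small, then at most one sheet is active at each point
  of zero energy.  Otherwise, letting $\delta\to0$ and using
  \eqref{eqn:energy}, we would obtain a point $(q,v)\in Y_s$ and two
  different branches of the traces through $q$, both tangent to $v$.
  This contradicts (*), whether or not $v=0$.

  {\em Step 2.\/} In any sheet, define
  \[
  G(x,y)\eqdef-2V_s\,A_y/A-\partial_yV_s.
  \]
  The $y$-component of Newton's equation is $\ddot y=AA_y\dot
  x^2-\partial_yV_s$.  Since $A^2\dot x^2=|v|^2-\dot y^2$, equation
  \eqref{eqn:energy} gives
  \begin{equation}
  \label{eqn:force}
  \left|AA_y\dot x^2-\partial_yV_s-G(x,y)\right|\le C(\dot y^2+\delta^2).
  \end{equation}
  The same computation for $\Gamma_j^s$ shows that $G(x,0)=0$ along the
  trace, not including the added pieces.  By \eqref{eqn:energy}, a
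  point of zero energy can lie beyond an endpoint of the trace only by
  a distance $C(|y|+\delta^2)$ in the $x$ direction.  Hence
  \begin{equation}
  \label{eqn:G}
  |G(x,y)|\le C(|y|+\delta^2)
  \end{equation}
  at all points of zero energy.  On $Y_s$, both \eqref{eqn:force} and
  \eqref{eqn:G} hold with $\delta=0$.

  {\em Step 3.\/} If no sheet is active, then Newton's equation holds
  exactly.  If a sheet is active, use its coordinates and let
  $\tau=sa_jd_j\in[0,1]$.  The $x$-component of the Euler-Lagrange
  equation is the same as Newton's, and the $y$-component is
  \[
  \big(1+\tau b_\delta(y)\psi_\delta''(\dot y)\big)\ddot y
  =AA_y\dot x^2-\partial_yV_s+\tau b_\delta'(y)\rho_\delta(\dot y).
  \]
  By \eqref{eqn:force} and \eqref{eqn:G}, we have $|AA_y\dot
  x^2-\partial_yV_s|\le C\delta$.  Also $|b_\delta'\rho_\delta|\le
  C\delta$.  Since $\psi_\delta''\ge0$, we obtain \eqref{eqn:key} and
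  $|\ddot y|\le C\delta$, and hence \eqref{eqn:newton}.  In a sheet which
  is not active, the left side of \eqref{eqn:key} is zero.  Finally,
  \eqref{eqn:ode} follows from \eqref{eqn:newton}, \eqref{eqn:force}
  and \eqref{eqn:G}.
\end{proof}

For $z\in Y_s\setminus\hat\Gamma^s$, let $n_j^s(z)$ be the number of
pairs $(t,t')$, with $t\in[0,1]$ and $t'$ in the domain of
$\Gamma_j^s$, such that $\pr\varphi^t(z)=\pr\Gamma_j^s(t')$.  By (*),
these crossings are transverse and lie in the interior of $\Omega_s$.

\begin{lemma}
\label{lem:M}
There is a constant $M$ such that $\int_t^{t+1}W_j\,dt'\le M$ along
every solution, and $n_j^s\le M$ on $Y_s\setminus\hat\Gamma^s$.
\end{lemma}

\begin{proof}
  It suffices to obtain such bounds on time intervals of a fixed small
  length.  During such an interval, the solution comes within
  $|y|\le\delta$ in a bounded number of sheets, and each of these is
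  defined along the whole interval.  Fix one, and a time $t_0$ with
  $|y(t_0)|\le\delta$.  Let $\zeta=(y,\dot y)$, with the maximum norm.
  By \eqref{eqn:ode} and Gronwall's inequality, if the interval is
  short enough then
  \[
  |\zeta(t)-\zeta(t_0)|\le\tfrac14\big(|\zeta(t_0)|+\delta\big)
  \]
  throughout.  If $|\dot y(t_0)|\ge\delta$, then $\dot y$ does not
  change sign, so $\int b_\delta(y)|\dot y|\,dt\le1$.  If not, then
  $|\dot y|\le2\delta$ throughout, so $b_\delta(y)|\dot y|\le2\max b$.
  Since $\psi_\delta(\dot y)\le|\dot y|+\delta^3$, the first bound
  follows.

  For the second, apply the same inequality with $\delta=0$ at a time
  $t_0$ when the trajectory meets the trace.  Then $\dot y(t_0)\ne0$, so
  $y$ has no other zero in the interval.
\end{proof}

Extend $n_j^s$ to $Y_s$ by setting it equal to $M$ on $\hat\Gamma^s$.
Then $n_j^s(z)$ is bounded and upper semicontinuous as a function of
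$(s,z)$.  If $\gamma$ is an orbit outside $\hat\Gamma^s$, then $\int
n_j^s\,d\mu_\gamma$ is the number of crossings of $\gamma$ with
$\Gamma_j^s$ in the plane.  Write $n_j=n_j^0$, and define
\begin{equation}
\label{eqn:kappa}
\kappa_0\eqdef\frac1{\mc{A}(m)}\bigg(\int_\Omega f\,dq
+\frac2\pi\sum_ja_j\mc{A}(\Gamma_j)\bigg).
\end{equation}

\begin{proposition}
\label{prop:surgery}
There is a smooth family of contact forms $\lambda_{s,\delta}$, for a
fixed contact structure on $Y$, with the following properties:
\begin{description}
\item{(a)} $\vol(\lambda_{0,\delta})=2\pi\mc{A}(m)$, and as $s\to0$ we
  have
  \[
  \liminf_{\delta\to0}\vol(\lambda_{s,\delta})\ge
  2\pi\mc{A}(m)\big(1+2\kappa_0s+o(s)\big).
  \]
\item{(b)} All Reeb orbits $\gamma$ of $\lambda_{s,\delta}$ satisfy
  $\big|\int_\gamma\partial_\delta\lambda_{s,\delta}\big|\le
  O(\delta)\int_\gamma\lambda_{s,\delta}$, uniformly in $\gamma$.
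\item{(c)} Suppose that $s_n\to s$ and $\delta_n\to0$, and that
  $\gamma_n$ is a Reeb orbit of $\lambda_{s_n,\delta_n}$ with bounded
  action.  Then after passing to a subsequence, there is an orbit
  $\gamma$ of $V_s$ such that
  \begin{gather*}
  \lim_{n\to\infty}\int_{\gamma_n}\lambda_{s_n,\delta_n}
  =(1+O(s))\mc{A}(\gamma),\\
  \limsup_{n\to\infty}\int_{\gamma_n}(\partial_s\lambda)_{s_n,\delta_n}
  \le\int\Big(f+\sum_ja_jn_j^s\Big)d\mu_\gamma.
  \end{gather*}
\end{description}
\end{proposition}

\begin{proof}
  {\em Step 1.\/} We first define the contact forms.  Let
  $H_{s,\delta}(q,p)$ be the Legendre transform of \eqref{eqn:L}.  It
  is smooth, and it is even and strictly convex in $p$.  The function
  $U(q)=H_{s,\delta}(q,0)=V_s(q)-sW(q,0)$ differs from $V_s$ by
  $O(\delta)$ in $C^1$.  So $N$ is a well for $U$, and the sets
  \[
  X_{s,\delta}\eqdef\{(q,p)\mid q\in N,\;H_{s,\delta}(q,p)\le0\}
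  \]
  form a smooth family of compact domains, with $\partial
  X_{0,\delta}=Y$.

  As usual for mechanical systems, consider the $1$-form
  $p\,dq-\epsilon\,d(p\cdot\nabla U)$.  On the Hamiltonian vector field,
  $p\,dq$ is positive except where $p=0$.  At points of $\partial
  X_{s,\delta}$ with $p=0$, the second term takes the value
  $\epsilon|\nabla U|^2>0$.  So if $\epsilon=\epsilon(s,\delta)$ is a
  sufficiently small positive smooth function, this $1$-form restricts
  to a contact form on $\partial X_{s,\delta}$.  Its Reeb orbits are the
  periodic solutions, reparametrized.  The set of parameters
  $(s,\delta)$ is contractible.  So by Gray's theorem with parameters,
  there is a smooth family of diffeomorphisms $Y\to\partial
  X_{s,\delta}$ which pull back these forms to contact forms
  $\lambda_{s,\delta}$ for a single contact structure.

  Let $\gamma$ be a Reeb orbit, regarded as a solution with period $T$,
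  and let $r$ denote either $s$ or $\delta$.  If $Z$ is the
  $r$-derivative of the above family of embeddings, then
  $\partial_r\lambda$ is the pullback of $\imath_Z(dp\wedge dq)$ plus an
  exact form.  Since $dH(Z)=-\partial_rH=\partial_rL$, we get
  \begin{equation}
  \label{eqn:first}
  \int_\gamma\lambda_{s,\delta}=\int_0^Tv\cdot\partial_vL\,dt,\qquad
  \int_\gamma\partial_r\lambda_{s,\delta}=\int_0^T\partial_rL\,dt.
  \end{equation}
  We have $0\le v\cdot\partial_vW\le W$, and $\int_0^TW_j\,dt\le MT$ by
  Lemma~\ref{lem:M}.  Therefore
  \begin{equation}
  \label{eqn:action}
  \int_0^T|v|^2dt\le\int_\gamma\lambda_{s,\delta}\le
  \int_0^T|v|^2dt+O(s)T.
  \end{equation}
  Next, integrating $\frac{d}{dt}(v\cdot\nabla V_s)$ over a period and
  using \eqref{eqn:newton} gives $\int|\nabla V_s|^2dt\le
  C\int|v|^2dt+C\delta T$.  By \eqref{eqn:energy}, $|v|^2+|\nabla
  V_s|^2$ has a positive lower bound.  Hence
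  \begin{equation}
  \label{eqn:period}
  T\le C\int_0^T|v|^2dt.
  \end{equation}

  {\em Step 2.\/} We prove (a).  By Stokes' theorem,
  $\vol(\lambda_{s,\delta})$ is twice the Euclidean volume of
  $X_{s,\delta}$.  For $s=0$ the latter is $\pi\mc{A}(m)$.  For
  $q\in\Omega_s$, put $R=\sqrt{-2V_s(q)}$.  The fiber of $X_{s,\delta}$
  over $q$ consists of those $p$ with $p\cdot v\le L_{s,\delta}(q,v)$
  for all $v$, and
  \[
  L_{s,\delta}(q,v)\ge R|v|+s\sum a_jd_jb_\delta(y)|dy(v)|.
  \]
  So the fiber contains the Minkowski sum of the disk of radius $R$ with
  one segment of length $2sa_jd_jb_\delta(y)$ for each sheet.  By
  Steiner's formula, its area is at least $\pi R^2+4Rs\sum
  a_jd_jb_\delta(y)$.  Now integrate over $\Omega_s$ and let
  $\delta\to0$.  The integral of $d_jR$ along the $j^{th}$ trace with
  respect to arc length is $\mc{A}(\Gamma_j^s)$.  So the limit is
  \[
  \int_{\Omega_s}\pi R^2\,dq+4s\sum_ja_j\mc{A}(\Gamma_j^s)
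  =\pi\mc{A}(m)+2\pi s\int_\Omega f\,dq+4s\sum_ja_j\mc{A}(\Gamma_j)+o(s).
  \]
  In view of \eqref{eqn:kappa}, this proves (a).

  {\em Step 3.\/} We claim that for $r=s$ and for $r=\delta$, every
  periodic solution satisfies
  \begin{equation}
  \label{eqn:parts}
  \int_0^Ts\,\partial_rW\,dt=O(\delta)T.
  \end{equation}
  In each sheet define a function $h$ of $q$ as follows.  If $r=s$, let
  $h=\partial_sy$, the derivative of the coordinate $y$ at a fixed point
  of the plane.  If $r=\delta$, let $h=-y/\delta$.  In both cases
  $h=O(1)$ on the support of $b_\delta(y)$.  Using
  $\psi_\delta(\dot y)=\dot y\psi_\delta'(\dot y)+\rho_\delta(\dot y)$,
  we compute
  \begin{align*}
  \partial_s(b_\delta\psi_\delta)&=\psi_\delta'\,\tfrac{d}{dt}(b_\delta h)
  +b_\delta'h\rho_\delta,\\
  \partial_\delta(b_\delta\psi_\delta)&=\psi_\delta'\,\tfrac{d}{dt}(b_\delta h)
  +\partial_y(b_\delta h)\rho_\delta+3\delta^{-1}b_\delta\rho_\delta.
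  \end{align*}
  Here the second line uses $\partial_\delta b_\delta=\partial_y(b_\delta
  h)$ and $\partial_\delta\psi_\delta=3\rho_\delta/\delta$.  Each term
  containing $\rho_\delta$ is $O(\delta)$.  The sum of
  $a_jd_j\psi_\delta'(\dot y)b_\delta(y)h$ over all sheets is a smooth
  function of $(q,v)$, so we can integrate by parts.  This gives
  \[
  \int_0^Ts\,\partial_rW\,dt=-\int_0^T\sum sa_jd_j\,h\,b_\delta(y)
  \psi_\delta''(\dot y)\,\ddot y\,dt+O(\delta)T,
  \]
  and \eqref{eqn:parts} follows from \eqref{eqn:key}.  Since
  $\partial_\delta L=s\,\partial_\delta W$, equations
  \eqref{eqn:first}--\eqref{eqn:parts} prove (b).

  {\em Step 4.\/} We prove (c).  By \eqref{eqn:action} and
  \eqref{eqn:period}, the periods $T_n$ of the solutions $\gamma_n$ are
  bounded.  By \eqref{eqn:energy} and \eqref{eqn:newton}, a subsequence
  of these solutions converges in $C^1$ to a trajectory in $Y_s$.  We
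  can assume that the actions converge and that $T_n\to T$.  We have
  $T>0$ because $Y_s$ contains no equilibrium.  So the limit is an
  orbit $\gamma$ of period $T$, and the first assertion follows from
  \eqref{eqn:action} and \eqref{eqn:period}.

  Since $\partial_sL=f+W+s\,\partial_sW$, it remains by
  \eqref{eqn:first} and \eqref{eqn:parts} to show that
  \[
  \limsup_{n\to\infty}\int_0^{T_n}W_j\,dt\le\int n_j^s\,d\mu_\gamma.
  \]
  If $\gamma$ lies in $\hat\Gamma^s$, then the right side is $MT$ and we
  apply Lemma~\ref{lem:M}.  Otherwise $\gamma$ crosses the $j^{th}$ trace
  transversely, a finite number of times.  For $n$ large, $\gamma_n$
  enters the region $|y|\le\delta_n$ only near these crossings, and
  there $|\dot y|$ is bounded away from zero.  Thus each crossing with
  the trace contributes exactly $d_j$ to both sides.
\end{proof}

\section{The crossing inequality}
\label{sec:crossing}

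We continue with the notation of \S\ref{sec:surgery}.  The next
proposition is where ECH is forced to detect the surgery.

\begin{proposition}
\label{prop:crossing}
For every $\kappa<\kappa_0$ there are arbitrarily small $s\ge0$ such
that $V_s$ has an orbit $\gamma$ with
\[
\int\Big(f+\sum_ja_jn_j^s\Big)d\mu_\gamma>\kappa\mc{A}(\gamma).
\]
More precisely, for every $s_1>0$ this holds for some $s\in[0,s_1]$.
\end{proposition}

\begin{proof}
  Suppose that there is no such orbit for $s\in[0,s_1]$, and choose
  $\kappa'\in(\kappa,\kappa_0)$.  By Proposition~\ref{prop:surgery}(c),
  after decreasing $s_1$ we have the following.  For each $\Lambda$, if
  $\delta'$ is sufficiently small, then for all $s\in[0,s_1]$, every
  Reeb orbit of $\lambda_{s,\delta'}$ with action $\le\Lambda$ satisfies
  \begin{equation}
  \label{eqn:short}
  \int_\gamma\partial_s\lambda_{s,\delta'}\le
  \kappa'\int_\gamma\lambda_{s,\delta'}.
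  \end{equation}

  Next we compare surgeries of different thickness.  By
  Proposition~\ref{prop:surgery}(b) and Lemma~\ref{lem:variation},
  applied in both directions, there is a constant $B$, independent of
  $k$ and $s$, such that
  \begin{equation}
  \label{eqn:thickness}
  e^{-B\delta}c_k(\lambda_{s,\delta})\le c_k(\lambda_{s,\delta'})\le
  e^{B\delta}c_k(\lambda_{s,\delta})\qquad\text{for }0<\delta'\le\delta.
  \end{equation}
  In particular, for each $k$ there is a number $\Lambda$ greater than
  $c_k(\lambda_{s,\delta'})$ for all $s$ and $\delta'$.

  Fix $s\in(0,s_1]$, $\delta$ and $k$.  Choose $\delta'\le\delta$ so
  small that \eqref{eqn:short} holds for this $\Lambda$.  Then by
  \eqref{eqn:thickness} and Lemma~\ref{lem:variation},
  \[
  c_k(\lambda_{s,\delta})\le e^{B\delta}c_k(\lambda_{s,\delta'})
  \le e^{B\delta+\kappa's}c_k(\lambda_{0,\delta'})
  \le e^{2B\delta+\kappa's}c_k(\lambda_{0,\delta}).
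  \]
  The two ends of this inequality do not involve $\delta'$.  So we can
  let $k\to\infty$, and the Weyl Law gives
  \[
  \vol(\lambda_{s,\delta})\le
  e^{4B\delta+2\kappa's}\vol(\lambda_{0,\delta}).
  \]
  Letting $\delta\to0$ and then $s\to0$, we deduce from
  Proposition~\ref{prop:surgery}(a) that $\kappa_0\le\kappa'$.  This is
  a contradiction.
\end{proof}

For a stable potential, we can now pass to a single measure which works
for all choices of the data.

\begin{proposition}
\label{prop:measure}
Let $V=V_0+u$ with $u\in\mc{O}_N$ stable.  Then there exists
$\mu\in\mc{C}(V)$ such that:
\begin{description}
\item{(i)} $\pr_*\mu$ is Lebesgue measure on $\Omega$.
\item{(ii)} For every regular orbit $\Gamma$ we have $\int
  n_\Gamma\,d\mu\ge\frac2\pi\mc{A}(\Gamma)$, where $n_\Gamma(z)$ is the
  number of crossings of $\pr\varphi^{[0,1]}(z)$ with $\pr\Gamma$.
\end{description}
\end{proposition}

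Note that by (i), $\mu$ gives measure zero to each trajectory, so the
values of $n_\Gamma$ on finitely many orbits do not matter.

\begin{proof}
  Let $\mc{P}$ be the set of $\mu\in\mc{C}(V)$ with
  $\mc{A}(\mu)=\mc{A}(m)$.  It is convex, and it is compact because the
  action of an invariant measure bounds its mass.  Fix
  $\Gamma_1,\ldots,\Gamma_J$ as in \S\ref{sec:surgery}, allowing $J=0$.
  The functions $n_j$ do not depend on $f$ or $a=(a_1,\ldots,a_J)$.  For
  $\mu\in\mc{P}$ and $(f,a)\in\mc{B}\times[0,\infty)^J$, define
  \[
  \Psi(\mu;f,a)\eqdef\int f\,d\mu-\int_\Omega f\,dq
  +\sum_ja_j\Big(\int n_j\,d\mu-\frac2\pi\mc{A}(\Gamma_j)\Big).
  \]

  Given $(f,a)$, apply Proposition~\ref{prop:crossing} with
  $\kappa\to\kappa_0$ to get orbits $\gamma_n$ of $V-s_nf$, where
  $s_n\to0$.  Since $u$ is stable, a subsequence of the associated
  probability measures converges to an element of $\mc{C}(V)$.  Rescale
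  it to obtain $\mu\in\mc{P}$.  By the upper semicontinuity of $n_j^s$,
  we have $\int(f+\sum_ja_jn_j)\,d\mu\ge\kappa_0\mc{A}(m)$.  In other
  words, $\Psi(\mu;f,a)\ge0$.

  The function $\Psi$ is affine and upper semicontinuous in $\mu$, and
  it is linear in $(f,a)$.  For such a function on the product of a
  compact convex set and a convex set, the minimax theorem \cite{fan}
  asserts that $\max_\mu\inf_{(f,a)}\Psi=\inf_{(f,a)}\max_\mu\Psi$.  So
  there is one $\mu\in\mc{P}$ with $\Psi(\mu;f,a)\ge0$ for all $(f,a)$.
  Taking $a=0$ and using the density of $\mc{B}$ gives (i).  Taking
  $f=0$ gives (ii) for $\Gamma_1,\ldots,\Gamma_J$, and hence also for
  their reversals.

  Finally, for each regular orbit $\Gamma$, the set of $\mu\in\mc{P}$
  satisfying (i) and the inequality in (ii) is closed, again by upper
  semicontinuity.  We have shown that these sets have the finite
  intersection property.  Since $\mc{P}$ is compact, they have a common
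  point.
\end{proof}

\section{Equidistribution}
\label{sec:equi}

It remains to identify the measure in Proposition~\ref{prop:measure}.

\begin{theorem}
\label{thm:rigid}
If $\mu\in\mc{C}(V)$ has properties (i) and (ii) of
Proposition~\ref{prop:measure}, then $\frac12(\mu+\iota_*\mu)=m$.
\end{theorem}

To prove this, we extend the crossing number to measures.  Given
$z,z'\in Y$, write $\varphi^t(z)=(q(t),v(t))$ and
$\varphi^t(z')=(q'(t),v'(t))$.  If $\chi:\R^2\to[0,1]$ is continuous,
let $i_\chi(z,z')$ be the sum of $\chi(q(t))$ over all pairs
$(t,t')\in[0,1]^2$ such that $q(t)=q'(t')$ and $v(t)\wedge v'(t')\ne0$.
For an invariant measure $\nu$, define
\[
I_\chi(\nu,\mu)\eqdef\iint i_\chi(z,z')\,d\nu(z)\,d\mu(z').
\]
If $\Gamma$ is a regular orbit, then $I_1(\mu_\Gamma,\mu)=\int
n_\Gamma\,d\mu$.  Let $k_\epsilon$ be the characteristic function of the
disk of radius $\epsilon$ about the origin, divided by $\pi\epsilon^2$.

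\begin{lemma}
\label{lem:I}
Let $\mu$ be an invariant measure with property (i).
\begin{description}
\item{(a)} For every invariant measure $\nu$,
  \[
  I_\chi(\nu,\mu)\le\liminf_{\epsilon\to0}\iint\chi(q)\,k_\epsilon(q-q')\,
  |v\wedge v'|\,d\nu(q,v)\,d\mu(q',v').
  \]
  In particular, $I_\chi(\nu,\mu)\le\max_Y|v|^2\int\chi\,d\nu$.
\item{(b)} If $\chi$ is supported in the interior of $\Omega$, then
  $I_\chi(\nu,\mu)$ is upper semicontinuous in $\nu$.
\end{description}
\end{lemma}

\begin{proof}
  (a) The map $(t,t')\mapsto q(t)-q'(t')$ has Jacobian $|v(t)\wedge
  v'(t')|$, so it is a local diffeomorphism near each pair counted by
  $i_\chi$.  Hence for any $\sigma>0$,
  \[
  i_\chi(z,z')\le\liminf_{\epsilon\to0}\iint_{[-\sigma,1+\sigma]^2}
  \chi(q(t))\,k_\epsilon(q(t)-q'(t'))\,|v(t)\wedge v'(t')|\,dt\,dt'.
  \]
  Integrate this, using Fatou's lemma and the invariance of $\nu$ and
  $\mu$, and then let $\sigma\to0$.  The last assertion holds because
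  $\int k_\epsilon(q-q')\,d\mu(q',v')\le1$ by (i).

  (b) In the interior of $\Omega$, the trajectories project to geodesics
  of the Jacobi metric $-2V|dq|^2$.  So there is $r>0$ such that two
  segments of duration $r$ which meet $\op{supp}\chi$ have at most one
  transverse crossing.  Thus $i_\chi$ is bounded.  Suppose that $z_n\to
  z$.  For $\mu$-almost every $z'$, the trajectory of $z'$ is neither
  that of $z$ nor its reversal.  By (*), all of their crossings are then
  transverse, and so $\limsup_ni_\chi(z_n,z')\le i_\chi(z,z')$.  By
  Fatou's lemma, the bounded function $z\mapsto\int
  i_\chi(z,z')\,d\mu(z')$ is upper semicontinuous.  This implies (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}.]
  Choose $\nu_n\to\mu$, where each $\nu_n$ is a finite nonnegative
  combination of regular orbits.  By (ii), we have
  $I_1(\nu_n,\mu)\ge\frac2\pi\mc{A}(\nu_n)$.  If $\chi$ is supported in
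  the interior of $\Omega$, then Lemma~\ref{lem:I}(a), applied to
  $1-\chi$, gives
  \[
  I_\chi(\nu_n,\mu)\ge\frac2\pi\mc{A}(\nu_n)
  -\max_Y|v|^2\int(1-\chi)\,d\nu_n.
  \]
  Let $n\to\infty$, using Lemma~\ref{lem:I}(b).  Then let $\chi$
  increase to $1$ on the interior of $\Omega$.  Since $I_1\ge I_\chi$,
  we conclude from (i) that
  \begin{equation}
  \label{eqn:lower}
  I_1(\mu,\mu)\ge\frac2\pi\mc{A}(\mu).
  \end{equation}

  On the other hand, write $v=|v|e^{i\theta}$, and let $w_l$ be the
  density of $\pr_*(|v|e^{2il\theta}\mu)$ with respect to Lebesgue
  measure.  By (i), $|w_l|\le w_0$ and $\|w_0\|_{L^2}^2=\mc{A}(\mu)$.  We
  have the absolutely convergent expansion
  \[
  |v\wedge v'|=|v||v'|\,|\sin(\theta-\theta')|
  =\frac2\pi|v||v'|\sum_{l\in\Z}\frac{e^{2il(\theta-\theta')}}{1-4l^2}.
  \]
  Also $k_\epsilon*w_l\to w_l$ in $L^2$, and
  $\|k_\epsilon*w_l\|_{L^2}\le\|w_0\|_{L^2}$.  So
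  Lemma~\ref{lem:I}(a) gives
  \begin{equation}
  \label{eqn:upper}
  I_1(\mu,\mu)\le\frac2\pi\bigg(\mc{A}(\mu)
  -\sum_{l\ne0}\frac{\|w_l\|_{L^2}^2}{4l^2-1}\bigg).
  \end{equation}
  By \eqref{eqn:lower} and \eqref{eqn:upper}, $w_l=0$ for all $l\ne0$.
  That is, over almost every $q\in\Omega$, the conditional measure of
  $\mu$ on the circle of velocities has no nonconstant even Fourier
  modes.  Averaging with $\iota$ removes the odd modes, and leaves the
  uniform measure.
\end{proof}

We can now assemble the proofs of the main results.

\begin{proof}[Proof of Theorem~\ref{thm:main}.]
  Recall that we have normalized $E=0$.  Let $D$ be a closed disk.  The
  set of $u\in\mc{B}$ such that $V_0+u$ has no critical point in $D$
  with value $0$ is open.  To see that it is dense, choose $w\in\mc{B}$
  which is positive near $D$.  If $t$ is a regular value of
  $-(V_0+u)/w$ near $D$, then $u+tw$ lies in this set, and by Sard's
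  theorem there are arbitrarily small such $t$.  So $0$ is a regular
  value of $V_0+u$ for generic $u$.

  Let $N$ range over the finite unions of closed squares with rational
  vertices.  By Lemma~\ref{lem:stable}, a generic $u$ is also stable for
  every $N$ such that $u\in\mc{O}_N$.  Fix such a $u$, and let
  $V=V_0+u$.  Each compact component $Y$ of the zero energy level lies
  over one of these wells $N$.  Proposition~\ref{prop:measure} provides
  a measure $\mu\in\mc{C}(V)$, and by Theorem~\ref{thm:rigid},
  \[
  m=\tfrac12(\mu+\iota_*\mu)\in\mc{C}(V).
  \]
  Thus the periodic orbits, and in fact the regular ones, equidistribute
  in $Y$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}.]
  (a) For all small $u$, the given component persists and still meets
  $\mc{U}$.  Residual subsets of $\mc{B}$ are dense.  So by the
  preceding proof, there are arbitrarily small $u$ for which a regular
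  orbit meets $\mc{U}$.  This orbit survives when $u$ is replaced by a
  sufficiently close element of any dense subspace of $\mc{B}$.

  (b) All energy levels of $V_0+u$ are compact, and the union of the
  levels of rational energy is dense in $\R^4$.  Apply
  Theorem~\ref{thm:main} to each rational $E$.
\end{proof}

\end{document}
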